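\documentclass[12pt,reqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\dist}{dist}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\e}{\mathrm e}
\newcommand{\im}{\mathrm i}
\newcommand{\Dir}{\mathrm D}
\newcommand{\cN}{\mathcal N}
\newcommand{\cA}{\mathcal A}
\newcommand{\bp}{\mathbf p}
\newcommand{\one}{\mathbf 1}

\begin{document}
\title[Gaps of carbon nano-structures]
{On the spectral gaps of carbon nano-structures in a magnetic field}
\author{Claude}
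\date{Autonomous unpublished manuscript}

\begin{abstract}
The spectral gaps of the quantum graph model of graphene, and of all
single-wall nano-tubes, are classified for every irrational magnetic flux
$\alpha$ per hexagon. The gap labelled $m+n\alpha$ is closed if $m$ and $n$
are both even, and open otherwise. For graphene, all rational fluxes with
odd denominator are settled as well.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

Kuchment and Post \cite{KP} modelled graphene and carbon nano-tubes by
Schr\"odinger operators on hexagonal metric graphs, and expressed the
spectra through the Hill discriminant of the potential on one edge. By
\cite[Theorem 3.6]{KP}, graphene has no gap inside a band of the Hill
operator. The only candidate is closed by a conical (Dirac) point. In a
nano-tube this gap may open, depending on the chirality.

A constant magnetic field changes the picture. Let $2\pi\alpha$ be the flux
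through a hexagon. Becker, Han and Jitomirskaya \cite{BHJ} extended the
graphene theorem of \cite{KP} to all $\alpha$ (see also \cite{BZ}). For
irrational $\alpha$, they showed that the continuous spectrum is a Cantor
set of measure zero. For rational $\alpha$, it consists of bands that do
not overlap, but might touch \cite{BHJ,HKR}. These results do not tell which
gaps are present. Gap labelling gives a necessary condition: the number of
states per cell between the Dirac point and a gap has the form $m+n\alpha$
with integers $m$ and $n$.

On the square lattice, the question whether all labels occur is the Dry Ten
Martini Problem for the almost Mathieu operator, and the answer is yes. The
non-critical case is due to Avila, You and Zhou \cite{AYZ}. The critical
(isotropic) case was settled recently by Borgnia and Faust \cite{BF}, and
work of Avila, You and Zhou on it is reported in \cite{GJY}. Han \cite{Han}
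treated the non-self-dual extended Harper's model with Diophantine flux. His
method does not apply to the singular Jacobi matrices that arise from
graphene, as is explained in \cite{BHJ}.

In this paper we answer the question for graphene, for every irrational
$\alpha$. The answer differs from that for the square lattice: in each Hill
band, \emph{the gap labelled $m+n\alpha\in(-1,1)$ is open if and only if $m$
and $n$ are not both even}. The Dirac point of \cite{KP} is the case
$m=n=0$. It thus belongs to a family of closed gaps that is dense in the
continuous spectrum. We also classify the gaps of the tight-binding operator
with three arbitrary positive hopping amplitudes. For $\alpha=p/q$ with $q$
odd, we show that inside a Hill band the bands touch at the Dirac point
only. The gap structure found in \cite{KP} is the case $q=1$.

To open gaps we use the strategy of Borgnia and Faust \cite{BF}, which has a
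precursor in the work of Riedel \cite{Riedel}. A gap is opened at small
coupling, and it survives because the maximum of the logarithmic potential
over it is monotone in the coupling. Their monotonicity rests on a balance
identity along the diagonals of $\ZZ^2$, and we need a hexagonal counterpart
of it. Gaps are shown to be closed by a different argument, which compares
three reflection indices by means of the threefold rotation. Parity effects
have been seen before. Sato, Tobe and Kohmoto \cite{STK} studied the
honeycomb lattice with rational flux by perturbation theory in one weak
hopping, and found that the leading amplitude vanishes for certain parities
of the label. Borgnia, Faust and Li \cite{BFL} proved that the gaps with
even winding number collapse in another model, the unitary almost Mathieu
operator at boundary coupling.

Section~\ref{sec:structures} defines the operators and recalls their
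reduction to the combinatorial graph. Section~\ref{sec:discrete} contains
most of the work and ends with Theorem~\ref{thm:discrete} on tight-binding
operators. The main result for graphene is Theorem~\ref{thm:graphene} in
Section~\ref{sec:graphene}. Nano-tubes are treated in
Section~\ref{sec:tubes}. Section~\ref{sec:remarks} lists some consequences
and the case that we leave open.

\section{Magnetic Schr\"odinger operators on carbon nano-structures}
\label{sec:structures}

\subsection{Graphene}
We use coordinates in which the threefold symmetry is visible. Let
$e_1,e_2,e_3$ be the standard basis of $\ZZ^3$, let $o$ be the origin and
$\one=(1,1,1)$, and put
\[
 V_i=\{x\in\ZZ^3 : x_1+x_2+x_3=i\},\qquad V=V_0\cup V_1 .
\]
Join each $x\in V_0$ to $x+e_j\in V_1$ by an edge of \emph{type} $j$, for
$j=1,2,3$. Projecting along $\one$, one sees that the resulting graph $G$ is
the hexagonal lattice. For adjacent vertices $x,x'$ let
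\begin{equation}\label{eq:gauge}
 \gamma(x,x')=\frac{\pi\alpha}{3}\det(x,x',\one).
\end{equation}
These phases add up to $2\pi\alpha$ around each positively oriented hexagon.
They are invariant under cyclic permutations of the coordinates, that is,
under the rotations by $\pm2\pi/3$ about $o$.

Identify the edge from $x\in V_0$ to $x'\in V_1$ with $[0,1]$. Let
$q_0\in L_2(0,1)$ be real and even, $q_0(t)=q_0(1-t)$. The magnetic graphene
Hamiltonian $H_\alpha$ acts on this edge as
\[
 \Bigl(-\im\frac{d}{dt}+\gamma(x,x')\Bigr)^2+q_0(t).
\]
Its domain consists of the functions in $\bigoplus_e H^2(e)$ that are
continuous on $G$ and whose outgoing covariant derivatives add up to zero at
each vertex. Up to a gauge transformation this is the operator of
\cite{BHJ}, and $H_0$ is the operator of \cite{KP}. The associated
\emph{tight-binding operator} on $\ell_2(V)$ is
\begin{equation}\label{eq:tb}
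 (h_\alpha\psi)(x)=\sum_{x'\sim x}\e^{\im\gamma(x,x')}\psi(x').
\end{equation}

\subsection{Nano-tubes}
For $\bp\in V_0\setminus\{o\}$, the nano-tube is the graph
$T_\bp=G/\ZZ\bp$. Replace \eqref{eq:gauge} by any $\bp$-periodic
antisymmetric phases with the same sum $2\pi\alpha$ around each hexagon.
Thus $\alpha$ measures the field normal to the surface of the tube, while
the flux through a chosen loop around the tube is arbitrary. The definitions
above then give operators $H_{\alpha,\bp}$ and $h_{\alpha,\bp}$ on $T_\bp$.

\subsection{Reduction to the combinatorial graph}
Let $D(\lambda)$ be the discriminant of the Hill operator with the
periodically extended potential $q_0$, and let $B_0,B_1,\dots$ be its bands.
Let $\Sigma^\Dir$ be the Dirichlet spectrum of $-d^2/dt^2+q_0$ on $[0,1]$.
We will use the following known facts.

\begin{proposition}\label{prp:reduction}\indent
\begin{enumerate}
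\item[(i)] The function $D$ maps each $B_k$ homeomorphically onto $[-2,2]$.
 The set $\Sigma^\Dir$ consists of one end point of each (possibly closed)
 gap between consecutive bands \cite{Eastham,KP}.
\item[(ii)] One has
 $\sigma(H_\alpha)=\Sigma^\Dir\cup D^{-1}\bigl(\frac23\sigma(h_\alpha)\bigr)$,
 and likewise for $H_{\alpha,\bp}$ and $h_{\alpha,\bp}$.
\end{enumerate}
\end{proposition}

Away from $\Sigma^\Dir$, part (ii) is the spectral correspondence for
equilateral graphs \cite{BGP,Pan}. If $\lambda\in\Sigma^\Dir$, place a
multiple of the Dirichlet eigenfunction on each edge of a finite subgraph
that has more edges than vertices. Each vertex imposes one linear condition
on the coefficients, so $\lambda$ is an eigenvalue.

\section{Spectra of tight-binding operators}
\label{sec:discrete}

We will deform $h_\alpha$ by giving different weights to the three types of
edges. Let $h_j$ be the part of \eqref{eq:tb} that comes from the edges of
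type $j$. It is a self-adjoint unitary operator. Put
\[
 h=a_1h_1+a_2h_2+a_3h_3,\qquad a_1,a_2,a_3>0 .
\]
The matrix entries of an operator $X$ are denoted by $X(x,x')$.

The translations and the point reflection $x\mapsto e_3-x$ generate a group
that acts transitively on $V$, preserves the types of edges, and changes
$\gamma$ by gauge transformations. Hence $X(x,x)$ does not depend on $x$
when $X$ lies in the $C^*$-algebra generated by the $h_j$. Since
$(h_jX)(o,o)=(Xh_j)(e_j,e_j)$, the state $\tau(X)=X(o,o)$ is a trace on this
algebra. In particular, all vectors $\delta_x$ have the same spectral
measure $\mu$ with respect to $h$, and so $\supp\mu=\sigma(h)$. The measure
$\mu$ is even, because $G$ is bipartite. The function
\[
 \cN(E)=2\mu\bigl((-\infty,E]\bigr)-1
\]
is the integrated density of states per cell, counted from zero energy. For
$\nu\in(-1,1)$, we say that \emph{the gap labelled $\nu$ is open} if
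$\cN(E)=\nu$ for some $E\notin\sigma(h)$. These $E$ then form a single
bounded gap.

A permutation of the coordinates permutes the weights and at most conjugates
the phases. So $\mu$ is symmetric in $a_1,a_2,a_3$. We will also use three
standard facts.

First, $\cN(E)$ is locally constant in $(E,a_1,a_2,a_3)$ as long as
$E\notin\sigma(h)$, since projections that are close in norm have equal
traces.

Second, if $f$ is holomorphic near $\sigma(h)$, then $f(h)(x,o)$ decays
exponentially in $|x|$ (the Combes--Thomas estimate). For resolvents, the
bound depends only on the weights and on the distance to the spectrum.

Third, the unitaries $U=h_3h_1$ and $W=h_3h_2$ on $\ell_2(V_0)$ commute up
to the factor $\e^{\pm2\pi\im\alpha}$ and generate the rotation algebra
$\cA_\alpha$ in its regular representation. One has
\begin{equation}\label{eq:Z}
 h^2|_{\ell_2(V_0)}=Z^*Z,\qquad Z=a_1U+a_2W+a_3 .
\end{equation}
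For irrational $\alpha$, the trace of a projection in $\cA_\alpha$ belongs
to $\ZZ+\alpha\ZZ$ \cite{PV,Rieffel}. If $0\le E\notin\sigma(h)$, then
$\cN(E)=\mu([-E,E])$ is such a trace. By the evenness of $\mu$,
\begin{equation}\label{eq:labelling}
 \cN(E)\in\ZZ+\alpha\ZZ
 \qquad\text{for irrational $\alpha$ and }E\in\RR\setminus\sigma(h).
\end{equation}

We now reduce $h$ to a family of Jacobi matrices. For $x\in V$ put
\[
 \ell(x)=x_3-x_1-x_2,\qquad y(x)=x_1-x_2,\qquad s(x)=2x_3-x_1-x_2,
\]
and
\[
 \chi_\theta(x)=\exp\Bigl(-\im\pi y(x)\bigl(\theta+\tfrac{\alpha}{6}(s(x)+1)\bigr)\Bigr).
\]
Let $J_\theta$ be the self-adjoint tridiagonal matrix on $\ell_2(\ZZ)$ with
zero diagonal and
\[
 J_\theta(2k,2k-1)=c(\theta+k\alpha),\qquad J_\theta(2k,2k+1)=a_3,
\]
where $c(\theta)=a_1\e^{\im\pi\theta}+a_2\e^{-\im\pi\theta}$.

\begin{lemma}\label{lem:fibre}
The operator $h$ is unitarily equivalent to
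$\int_{[0,1]}^\oplus J_\theta\,d\theta$, and
$\sigma(h)=\bigcup_\theta\sigma(J_\theta)$. If $f$ is holomorphic near
$\sigma(h)$, then for all $\theta\in\RR$ and $\ell\in\ZZ$
\begin{equation}\label{eq:fibre}
 f(J_\theta)(\ell,0)=\sum_{\ell(x)=\ell}\chi_\theta(x)\,f(h)(x,o).
\end{equation}
\end{lemma}

\begin{proof}
On a level set of $\ell(x)$, the coordinate $y(x)$ runs once through the
integers of one parity. Hence
$\psi\mapsto\sum_{\ell(x)=\ell}\chi_\theta(x)\psi(x)$ is a unitary map of
$\ell_2(V)$ onto $L_2(I;\ell_2(\ZZ))$, for any interval $I$ of length one.
It takes $\delta_o$ to the constant function $\delta_0$. With primes
referring to $x'$, one has $\det(x,x',\one)=(sy'-ys')/2$, and so
\[
 \chi_\theta(x)\,\e^{\im\gamma(x,x')}\,\overline{\chi_\theta(x')}
 =\exp\Bigl(\im\pi(y'-y)\bigl(\theta+\tfrac\alpha6(s+s'+1)\bigr)\Bigr).
\]
Let $x\in V_0$ and $x_3=k$, so that $\ell=2k$ and $s=3k$. The neighbour
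$x+e_3$ has $\ell'=2k+1$ and $y'=y$. The neighbours $x+e_1$ and $x+e_2$ have
$\ell'=2k-1$, $s'=3k-1$ and $y'-y=\pm1$. This gives $J_\theta$. The
remaining claims follow by continuity in $\theta$.
\end{proof}

Let $K_\theta$ be the restriction of $J_\theta^2$ to the even sites $2k$,
which we index by $k$. These matrices are the fibres of $Z^*Z$. With
\[
 v(\theta)=|c(\theta)|^2=a_1^2+a_2^2+2a_1a_2\cos2\pi\theta,
\]
the diagonal entries of $K_\theta$ are $v(\theta+k\alpha)+a_3^2$. The entry
between $k-1$ and $k$ has modulus $a_3|c(\theta+k\alpha)|$.

The first step is to open gaps when $a_3$ is small. The parity of the label
enters through the zero of $c$, as in the computation of \cite{STK}.

\begin{lemma}\label{lem:seed}
Let $\alpha$ be irrational and $\nu=m+n\alpha\in(-1,1)$. Suppose that
$a_1\ne a_2$, or that $m$ and $n$ are not both even. Then the gap labelled
$\nu$ is open for all sufficiently small $a_3>0$.
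\end{lemma}

\begin{proof}
Write $t=a_3$. If $\nu=0$, then $|c|\ge|a_1-a_2|>0$, so $h$ is invertible
for small $t$. By symmetry we may now assume that $0<\nu<1$. Put
\[
 N=|n|\ge1,\qquad \theta_0=\tfrac12(1-\nu\sgn n),\qquad z_0=v(\theta_0)>0 .
\]
Then $\theta_0+N\alpha\equiv-\theta_0$ modulo $1$. On $\RR/\ZZ$, the
function $v$ equals $z_0$ only at $\pm\theta_0$, and $\{v\le z_0\}$ has
measure $\nu$. Also, $v'(\theta_0)\neq0$.

The function $c$ vanishes only if $a_1=a_2$ and $\theta\equiv1/2$. Since
$\alpha$ is irrational, $\theta_0+j\alpha\equiv1/2$ holds only if $2j=N$ and
$m$ is even. So the hypothesis gives $c(\theta_0+j\alpha)\ne0$ for all $j$.
Fix $\delta>0$ so small that
\begin{itemize}
\item $v'(\theta_0+\xi)\ne0$ and $c(\theta_0+\xi+j\alpha)\ne0$ for
 $|\xi|\le\delta$ and $1\le j\le N$;
\item $\dist(j\alpha,\ZZ)>3\delta$ for $1\le j\le 2N$.
\end{itemize}

Given $\theta$, call a site $k$ \emph{resonant} if $\theta+k\alpha$ is
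within $\delta$ of $\pm\theta_0$ modulo $1$. The resonant sites come in
disjoint pairs $\{k,k+N\}$, where $\theta+k\alpha\equiv\theta_0+\xi$ and
$|\xi|\le\delta$. No other site of $[k-N,k+2N]$ is resonant.

Write $K_\theta-t^2-z=X+tY$, where $X$ is diagonal with entries
$v(\theta+k\alpha)-z$. Let $Q$ be the projection onto the resonant sites.
Let $R$ be equal to $X^{-1}$ on the non-resonant sites and to zero on the
resonant ones. For real $z$ near $z_0$, the operator $R$ is bounded
uniformly in $\theta$. So for small $t$, the operator $X+tY$ is invertible
if and only if its Schur complement
\[
 S=Q\Bigl(X+\sum_{j\ge1}(-1)^{j-1}t^j\,Y(RY)^{j-1}\Bigr)Q
\]
is invertible on the range of $Q$. The $j$th term is a sum over
nearest-neighbour paths of length $j$ with resonant end points and
non-resonant interior points. For $j\le N$, such a path cannot connect two
different pairs. Therefore, in norm and uniformly in $\theta$,
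\[
 S=\bigoplus_{\text{pairs}}S_\xi+O(t^{N+1}),\qquad
 S_\xi=\begin{pmatrix}f_+&g\\ \bar g&f_-\end{pmatrix}.
\]
Here $f_\pm(\xi,z,t)$ are real and smooth, are the same functions for all
pairs, and satisfy $f_\pm(\xi,z,0)=v(\pm\theta_0+\xi)-z$. Only the direct
path from $k$ to $k+N$ contributes to $g$. Hence
\[
 |g|=t^N\,\frac{\prod_{j=1}^{N}|c(\theta_0+\xi+j\alpha)|}
 {\prod_{j=1}^{N-1}|v(\theta_0+\xi+j\alpha)-z|},
\]
which lies between two positive constant multiples of $t^N$.

Both $f_+$ and $f_-$ vanish at $(0,z_0,0)$, and their Jacobian in $(\xi,z)$
there is $-2v'(\theta_0)\ne0$. So they have a common zero $(\xi(t),z(t))$
that is continuous in $t$ and starts at $(0,z_0)$. Take $z=z(t)$. For small
$t$, the derivatives $\partial_\xi f_+$ and $\partial_\xi f_-$ have opposite
signs and are bounded away from zero on $[-\delta,\delta]$. With
$d=|\xi-\xi(t)|$, we get
\[
 -\det S_\xi=|g|^2-f_+f_-\ge C^{-1}(t^{2N}+d^2),\qquad
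 \|S_\xi\|\le C(t^N+d).
\]
Thus $\|S_\xi^{-1}\|=\|S_\xi\|/|\det S_\xi|=O(t^{-N})$. It follows that $S$
is invertible for all $\theta$ and all small $t>0$.

So $E(t)=(z(t)+t^2)^{1/2}$ is not in $\sigma(h)$, and its label does not
depend on $t$. As $t\to0$, the measure $\mu$ converges weakly to its value
at $t=0$. The latter has no atoms and gives mass $|\{v\le z_0\}|=\nu$ to
$[-\sqrt{z_0},\sqrt{z_0}]$. Hence the label is $\nu$.
\end{proof}

To follow a gap as $a_3$ grows, we use the logarithmic potential
\[
 \Lambda(E)=\int\log|E-E'|\,d\mu(E').
\]
We first find its value on the spectrum. For the almost Mathieu operator the
corresponding fact is in \cite{BJ}; see also \cite{BHJ,JM}.

For $z\in\CC$, let $d_N(\theta)$ be the determinant of the restriction of
$z-K_\theta$ to the sites $0,\dots,N-1$, with $d_0=1$ and $d_{-1}=0$. It is
a trigonometric polynomial of degree $N$, and its top coefficient has
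modulus $(a_1a_2)^N$. Put
\[
 M(\theta)=\begin{pmatrix}z-v(\theta)-a_3^2&-a_3^2v(\theta)\\1&0\end{pmatrix}.
\]
The three-term recurrence for the determinants gives
\begin{equation}\label{eq:transfer}
 M_N(\theta):=M(\theta+(N-1)\alpha)\cdots M(\theta)=
 \begin{pmatrix}
 d_N(\theta)&-a_3^2v(\theta)\,d_{N-1}(\theta+\alpha)\\
 d_{N-1}(\theta)&-a_3^2v(\theta)\,d_{N-2}(\theta+\alpha)
 \end{pmatrix}.
\end{equation}
Let $L(\alpha,z)=\lim_N N^{-1}\int_0^1\log\|M_N\|\,d\theta$. Avila,
Jitomirskaya and Sadel \cite{AJS} proved that the Lyapunov exponents of
analytic, possibly singular, matrix cocycles over a circle rotation are
jointly continuous in the frequency and the cocycle, at every point where
the frequency is irrational (see also \cite{JM}). In particular,
\begin{equation}\label{eq:AJS}
 L\text{ is continuous at }(\alpha,z)\text{ whenever $\alpha$ is irrational.}
\end{equation}

Suppose that $\alpha=p/q$ in lowest terms. Then $\tr M_q$ is a
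$1/q$-periodic trigonometric polynomial of degree $q$. Reading off its top
coefficient gives Chambers' formula (cf.\ \cite{HKR}), and the determinant
is computed directly:
\begin{equation}\label{eq:chambers}
\begin{split}
 \tr M_q(\theta)&=\Delta(z)-2(a_1a_2)^q\cos2\pi q\theta,\\
 b(\theta):=\sqrt{\det M_q(\theta)}&=a_3^q\prod_{k=0}^{q-1}|c(\theta+k\alpha)|
 =a_3^q\,\bigl|a_1^q-(-a_2)^q\e^{2\pi\im q\theta}\bigr|.
\end{split}
\end{equation}
Here $\Delta$ is a real monic polynomial of degree $q$. Replace the
off-diagonal entries of $K_\theta$ by their moduli, and let
$K_{\theta,\kappa}$ be the resulting $q\times q$ Bloch matrix with
multiplier $\e^{\im\kappa}$. Then
\begin{equation}\label{eq:bloch}
 \det(z-K_{\theta,\kappa})=\tr M_q(\theta)-2b(\theta)\cos\kappa .
\end{equation}

\begin{lemma}\label{lem:floor}
Let $\alpha$ be irrational and $a_1\ge a_2\ge a_3$. Then
$\Lambda(E)=\Lambda_0:=\frac12\log(a_1a_2)$ for all $E\in\sigma(h)$. In
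particular, $\mu$ has no atoms.
\end{lemma}

\begin{proof}
We first check the Thouless formula
\begin{equation}\label{eq:thouless}
 L(\alpha,z)=\int\log|z-E'^{\,2}|\,d\mu(E'),\qquad z\in\CC,
\end{equation}
by the argument of \cite{CS}. Let $z\notin\RR$. Deleting an end site
multiplies a determinant by a diagonal entry of a resolvent, whose modulus
is at most $1/|\operatorname{Im}z|$. So \eqref{eq:transfer} gives
$|d_N|\le\|M_N\|\le C(z)|d_N|$. The $\theta$-averaged eigenvalue
distributions of the restrictions of $K_\theta$ converge weakly to the image
of $\mu$ under squaring, since their moments do. This proves
\eqref{eq:thouless} off the real axis. Both sides are subharmonic in $z$, so
they agree everywhere. As $\mu$ is even, $L(\alpha,E^2)=2\Lambda(E)$.

Jensen's formula gives $\int_0^1\log|d_N|\,d\theta\ge N\log(a_1a_2)$
(Herman's bound). Hence $\Lambda\ge\Lambda_0$.

For the opposite bound, consider a rational flux $p/q$ and a point $E$ of
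the corresponding spectrum. For $z=E^2$, the expression \eqref{eq:bloch}
vanishes at some $(\theta,\kappa)$. The ordering of the weights gives
$b\le2(a_1a_2)^q$. So $|\Delta(z)|\le6(a_1a_2)^q$, and
$|\tr M_q|\le8(a_1a_2)^q$ for all $\theta$. The matrix $M_q$ is real with
non-negative determinant, so its spectral radius is at most
$\max(|\tr M_q|,b)$. Thus
\[
 L(p/q,E^2)\le\log(a_1a_2)+q^{-1}\log 8 .
\]
When $p/q\to\alpha$, the operators converge strongly. Hence every point of
$\sigma(h)$ is a limit of such points $E$, and \eqref{eq:AJS} gives
$\Lambda\le\Lambda_0$ on $\sigma(h)$.
\end{proof}

The next lemma is the hexagonal counterpart of the magnetic balance identity
of \cite{BF}. Consider the double sector
\[
 \Omega=\{x\in V: x_3\ge1,\ x_1\le0,\ x_2\le0\}\cup
        \{x\in V: x_3\le0,\ x_1\ge1,\ x_2\ge1\}.
\]

\begin{lemma}\label{lem:balance}
Let $E\in\RR\setminus\sigma(h)$ and $u=(E-h)^{-1}\delta_o$. If $u(o)=0$,
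then
\[
 -a_3\,\|u\|^2\,\re u(e_3)=\sum_{x\in\Omega}|u(x)|^2 .
\]
\end{lemma}

\begin{proof}
Let $w=(E-h)^{-1}u$, so that $w(o)=\|u\|^2$. Define an antisymmetric current
on the edges by
\[
 I(x,x')=\re\Bigl(\overline{u(x)}\,h(x,x')\,w(x')
                 -\overline{w(x)}\,h(x,x')\,u(x')\Bigr).
\]
The equations $hu=Eu-\delta_o$ and $hw=Ew-u$ give
$\sum_{x'}I(x,x')=-|u(x)|^2$ for $x\ne o$. Since $o\notin\Omega$, summation
over $\Omega$ yields
\begin{equation}\label{eq:gauss}
 \sum_{x\in\Omega}|u(x)|^2=\sum_{j=1}^3\sum_{x\in V_0}
 I(x,x+e_j)\bigl(1_\Omega(x+e_j)-1_\Omega(x)\bigr).
\end{equation}
All sums converge absolutely.

We claim that
\begin{equation}\label{eq:evencurrent}
 I(-x,-x+e_j)=I(x,x+e_j)\qquad\text{if }x\in V_0\text{ and }x_j=0 .
\end{equation}
The weights are arbitrary here, so by cyclic symmetry it suffices to take
$j=3$. The matrix $J_\theta$ is made real by conjugation with a diagonal
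unitary that equals $1$ at the sites $0$ and $1$. So the entries $(0,0)$ and
$(1,0)$ of $(E-J_\theta)^{-1}$ are real functions of $\theta$. Put
$x^k=k(e_1-e_2)$. By \eqref{eq:fibre}, these functions are
\[
 \sum_k\e^{-2\pi\im k(\theta+\alpha/6)}u(x^k)\qquad\text{and}\qquad
 \sum_k\e^{-2\pi\im k(\theta+\alpha/2)}u(x^k+e_3).
\]
Hence $u(x^k)$ and $u(x^k+e_3)$ turn into their complex conjugates when $k$
is replaced by $-k$. The same argument, applied to $(E-J_\theta)^{-2}$,
shows this for $w$. It also holds for
$h(x^k,x^k+e_3)=a_3\e^{-2\pi\im\alpha k/3}$. This proves
\eqref{eq:evencurrent}.

Let $\eta_j$ be the indicator function of $\{x_j\ge1\}$. Then
\[
 1_\Omega=\eta_3-\eta_1\eta_3-\eta_2\eta_3+\eta_1\eta_2 .
\]
The difference $1_\Omega(x+e_j)-1_\Omega(x)$ vanishes unless $x_j=0$. For
$j=1$ it then equals $\eta_2(x)-\eta_3(x)=\sgn x_2$, and for $j=2$ it equals
$\sgn x_1$. Both are odd in $x$. By \eqref{eq:evencurrent}, the edges of
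types $1$ and $2$ contribute nothing to \eqref{eq:gauss}. For $j=3$ the
difference is $1-\eta_1(x)-\eta_2(x)$. On the line $\{x^k\}$ this is $1$ at
$o$ and $0$ elsewhere. So the right-hand side of \eqref{eq:gauss} equals
$I(o,e_3)=-a_3\|u\|^2\re u(e_3)$.
\end{proof}

With the last two lemmas, the continuation argument of \cite{BF} applies.

\begin{lemma}\label{lem:continue}
Let $\alpha$ be irrational and $a_1\ge a_2\ge t_0>0$. If the gap labelled
$\nu\in(-1,1)$ is open for $a_3=t_0$, then it is open for all
$a_3\in[t_0,a_2]$.
\end{lemma}

\begin{proof}
Write $t=a_3$ and $\Lambda=\Lambda(E,t)$. The set $O$ of those
$t\in[t_0,a_2]$ for which the gap is open is relatively open. Let $t\in O$.
Inside the gap,
\[
 \partial_E\Lambda=u(o),\qquad \partial_E^2\Lambda=-\|u\|^2<0,\qquad
 \partial_t\Lambda=-\tau\bigl(h_3(E-h)^{-1}\bigr)=-u(e_3).
\]
The last formula uses that $\tau$ is a trace, and it shows that $u(e_3)$ is
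real. By monotone convergence, $\Lambda(\cdot,t)$ is continuous on the
closure of the gap. By Lemma~\ref{lem:floor}, it equals $\Lambda_0$ at both
ends. So it has a unique critical point $E(t)$ in the gap, this point
depends smoothly on $t$, and $\Lambda(E(t),t)>\Lambda_0$. At $E(t)$ we have
$u(o)=0$, and Lemma~\ref{lem:balance} gives
\[
 \frac{d}{dt}\Lambda(E(t),t)=-u(e_3)\ge0 .
\]

Suppose that $[t_0,t_1)\subset O$, where $t_0<t_1\le a_2$. Let $E_1$ be a
limit point of $E(t)$ as $t\uparrow t_1$. The function $\Lambda$ is upper
semicontinuous in $(E,t)$, being the infimum over $\varepsilon>0$ of the
continuous functions $\frac12\tau\bigl(\log((E-h)^2+\varepsilon)\bigr)$.
Hence
\[
 \Lambda(E_1,t_1)\ge\Lambda(E(t_0),t_0)>\Lambda_0 .
\]
The constant $\Lambda_0$ does not depend on $t$. By Lemma~\ref{lem:floor},
$E_1$ is not in the spectrum for $t=t_1$. Its label is $\nu$ by local
constancy, so $t_1\in O$. Thus $O=[t_0,a_2]$.
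\end{proof}

We turn to the closed gaps. In the next two lemmas all weights are equal to
$1$, and the flux $\beta$ varies near a given value $\alpha$, which may be
rational. We write $h_\beta$ for the operator \eqref{eq:tb}, $\cN_\beta$ for
its integrated density of states, and $P_\beta$ for its spectral projection
onto $(E,\infty)$. The first lemma is a well known form of the St\v reda
formula \cite{Streda}. We include a proof.

\begin{lemma}\label{lem:streda}
Let $\alpha\in\RR$ and $E\in\RR\setminus\sigma(h_\alpha)$. There are
integers $m,n$ such that, for all $\beta$ near $\alpha$,
\begin{equation}\label{eq:streda}
 E\notin\sigma(h_\beta)\qquad\text{and}\qquad \cN_\beta(E)=m+n\beta .
\end{equation}
The entries $P_\beta(x,o)$ are continuous in $\beta$ and decay exponentially
in $|x|$, uniformly for $\beta$ near $\alpha$.
\end{lemma}

\begin{proof}
The spectrum of a fixed self-adjoint polynomial in the generators of
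$\cA_\beta$ and their adjoints is continuous in $\beta$ in the Hausdorff
metric \cite{Elliott}. By \eqref{eq:Z}, the distance from $E$ to
$\sigma(h_\beta)$ is therefore bounded below on an interval around $\alpha$.
There $P_\beta$ is a Riesz integral over a fixed contour, on which the
resolvent kernels decay exponentially, uniformly in $\beta$. The
$\beta$-derivatives of the entries $h_\beta(x,x')$ are $O(1+|x|)$. So the
resolvent identity and dominated convergence show that each $P_\beta(x,o)$
is of class $C^1$ in $\beta$. The same then holds for
$F(\beta):=\cN_\beta(E)=1-2P_\beta(o,o)$.

By \eqref{eq:labelling}, the sets $\{\beta:F(\beta)=m+n\beta\}$ with
$m,n\in\ZZ$ cover the irrational points of the interval. Each of these sets
has at most countably many isolated points, and $F'=n$ at its other points.
So the continuous function $F'$ has countable range, and $F$ is affine. One
of the sets is infinite, which gives \eqref{eq:streda}.
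\end{proof}

Up to sign, $n$ is the Hall conductance of the gap. For irrational $\alpha$,
the pair $(m,n)$ is the one determined by the label.

\begin{lemma}\label{lem:parity}
The integers $m$ and $n$ in \eqref{eq:streda} are not both even.
\end{lemma}

\begin{proof}
Put $e_4=\one$. Every $x\in V_1$ is congruent modulo $2\ZZ^3$ to exactly one
of $e_1,\dots,e_4$. Define
\[
 \varphi_j(\beta)=\sum_{x\in V_1,\ x\equiv e_j}P_\beta(x,o),
 \qquad j=1,\dots,4 .
\]
By Lemma~\ref{lem:streda}, these functions are continuous near $\alpha$. The
cyclic permutation of the coordinates commutes with $h_\beta$ and fixes $o$.
Hence
\begin{equation}\label{eq:rotation}
 \varphi_1=\varphi_2=\varphi_3 .
\end{equation}
We will compute three combinations of the $\varphi_j$ at rational points.

Let $P^\theta$ be the spectral projection of $J_\theta$ onto $(E,\infty)$.
Now $c(\theta)=2\cos\pi\theta$, so $J_\theta$ and $P^\theta$ are real and
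symmetric. Let $\rho=\pm1$. Shifting by $2k$ sites gives
$P^\theta(\rho-2k,2k)=P^{\theta+k\beta}(\rho-4k,0)$. The vertices with
$\ell(x)=\rho-4k$ are the $x\in V_1$ with $x_3=(\rho+1)/2-2k$, and they
satisfy $s(x)+1=3x_3$. So \eqref{eq:fibre} reads
\[
 P^\theta(\rho-2k,2k)=\sum_{\substack{x\in V_1\\ x_3=(\rho+1)/2-2k}}
 \exp\Bigl(-\im\pi y(x)\bigl(\theta+\tfrac{\rho+1}{4}\beta\bigr)\Bigr)
 P_\beta(x,o).
\]
We sum over $k\in\ZZ$ in three cases:
\begin{equation}\label{eq:three}
\begin{aligned}
 &\text{(a)}\quad\rho=-1,&&\theta=0:
   &\sum_k P^\theta(-1-2k,2k)&=\varphi_1+\varphi_2,\\
 &\text{(b)}\quad\rho=1,&&\theta=-\beta/2:
   &\sum_k P^\theta(1-2k,2k)&=\varphi_3+\varphi_4,\\
 &\text{(c)}\quad\rho=1,&&\theta=(1-\beta)/2:
   &\sum_k(-1)^kP^\theta(1-2k,2k)&=\varphi_3-\varphi_4 .
\end{aligned}
\end{equation}
In (c) we used that $x_1+x_2=2k$, so that $(-1)^{k+y(x)/2}=(-1)^{x_1}$.

In the three cases, the entries $c_k=J_\theta(2k,2k-1)$ are
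\[
 2\cos\pi k\beta,\qquad 2\cos\pi(k-\tfrac12)\beta,\qquad
 -2\sin\pi(k-\tfrac12)\beta .
\]
Consider the reflection $\ell\mapsto\rho-\ell$ of $\ZZ$. The entry of
$J_\theta$ at its centre is positive. In cases (a) and (b), the reflection
preserves $J_\theta$. In case (c), it changes the sign of every $c_k$.

Now let $\beta=p/q$ be a reduced fraction near $\alpha$, with
\[
 \text{(a) $p$ odd, $q$ even;}\qquad\text{(b) $p$ odd, $q$ odd;}\qquad
 \text{(c) $p$ even, $q$ odd.}
\]
In case (a), $c_k=0$ exactly when $k\equiv q/2$ modulo $q$. In cases (b) and
(c), $c_k=0$ exactly when $k\equiv(q+1)/2$ modulo $q$. So $J_\theta$ splits
into blocks of size $2q$, which agree up to signs of the entries. The
reflection maps exactly one block to itself. It occupies the sites
$-q,\dots,q-1$ in case (a), and $1-q,\dots,q$ in the other cases. Only this
central block contributes to \eqref{eq:three}.

The $2q\times2q$ Bloch matrices of the operators $J_\theta$ form a connected
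family, and none of them has the eigenvalue $E$. So all of them, and hence
also the central block, have the same number of eigenvalues above $E$. By
\eqref{eq:streda}, this number is
\[
 N=q\bigl(1-\cN_\beta(E)\bigr)=q-mq-np .
\]

Replace the entries of the central block by their moduli, and let
$\widetilde P$ be the resulting spectral projection. This multiplies
$P^\theta(\rho-2k,2k)$ by the sign of the product of the off-diagonal
entries between the two sites. That sign is $1$ in cases (a) and (b), and
$(-1)^k$ in case (c). The reflection exchanges even and odd sites, and
$\widetilde P$ is symmetric. So each sum in \eqref{eq:three} equals
$\frac12\sum_\ell\widetilde P(\rho-\ell,\ell)$. This is half the trace of
the reflection on the range of $\widetilde P$.

A finite Jacobi matrix with positive off-diagonal entries has simple
eigenvalues, and its $j$th eigenvector from the top has $j-1$ sign changes.
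Our block commutes with the reflection, so this eigenvector has parity
$(-1)^{j-1}$. The trace in question is therefore $1$ for odd $N$ and $0$ for
even $N$.

Suppose that $m$ and $n$ are even. Then $N\equiv q$ modulo $2$. At fractions
of the types (a), (b) and (c) we get, respectively,
\[
 \varphi_1+\varphi_2=0,\qquad \varphi_3+\varphi_4=\tfrac12,\qquad
 \varphi_3-\varphi_4=\tfrac12 .
\]
The fractions of each type are dense. By continuity, all three identities
hold at $\beta=\alpha$. Thus $\varphi_1+\varphi_2=0$ and
$\varphi_3=\frac12$, which contradicts \eqref{eq:rotation}.
\end{proof}

The lemmas combine to the following classification.

\begin{theorem}\label{thm:discrete}
Let $\alpha$ be irrational and $a_1,a_2,a_3>0$. Every bounded gap of
$\sigma(h)$ has a label $\nu=m+n\alpha\in(-1,1)$ with $m,n\in\ZZ$.
Conversely, let such a $\nu$ be given.
\begin{enumerate}
\item[(i)] If $m$ and $n$ are not both even, the gap labelled $\nu$ is open.
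\item[(ii)] If $m$ and $n$ are both even, the gap labelled $\nu$ is open if
 and only if one of the weights is strictly larger than each of the other
 two.
\end{enumerate}
\end{theorem}

\begin{proof}
The first claim follows from \eqref{eq:labelling} and $\supp\mu=\sigma(h)$.
Order the weights so that $a_1\ge a_2\ge a_3$. Lemmas~\ref{lem:seed}
and~\ref{lem:continue} give (i), and they give the open gaps in (ii) when
$a_1>a_2$.

Let $a_1=a_2$; by scaling, we may take this value to be $1$. Suppose that a
gap with even $m$ and $n$ is open. By Lemma~\ref{lem:continue}, it stays
open when $a_3$ is raised to $1$. This is impossible by
Lemma~\ref{lem:parity}.
\end{proof}

\section{Spectra of magnetic graphene operators}
\label{sec:graphene}

From now on, all weights are equal to $1$. Before returning to the metric
graph, we consider a rational flux $\alpha=p/q$ in lowest terms. Put
$\epsilon=(-1)^{q-1}$ and $\Pi=\epsilon\Delta+3$. By \eqref{eq:chambers},
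$b(\theta)^2=2+2\epsilon\cos2\pi q\theta$, and \eqref{eq:bloch} becomes
\begin{equation}\label{eq:dispersion}
 \epsilon\det(z-K_{\theta,\kappa})
 =\Pi(z)-\bigl|b(\theta)+\epsilon\e^{\im\kappa}\bigr|^2 .
\end{equation}
The last term ranges over $[0,9]$. So $\Pi-\zeta$ has $q$ real roots for
every $\zeta\in[0,9]$, and $\sigma(Z^*Z)=\Pi^{-1}([0,9])$. It follows that
this set consists of $q$ non-overlapping intervals, each of which is mapped
monotonically onto $[0,9]$ (see \cite{HKR}). The first interval starts at
$0$, by \cite{HKR} or by Lemma~\ref{lem:parity} with $E=0$.

Thus $\sigma(h_\alpha)$ consists of $2q$ bands. The possible gaps between
them have the labels $r/q$ with $|r|<q$, and the gap with $r=0$ is closed.
For the square lattice, van Mouche \cite{vM} and Choi, Elliott and Yui
\cite{CEY} showed that only a central gap can close. The next lemma is a
hexagonal analogue.

\begin{lemma}\label{lem:rational}
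Let $0<|r|<q$. If $r$ is even or $q$ is odd, then the gap of $h_{p/q}$
labelled $r/q$ is open.
\end{lemma}

\begin{proof}
We may take $r>0$. Suppose that the $r$th and $(r+1)$st intervals of
$\sigma(Z^*Z)$ touch at $z>0$. Note that $\Pi$ tends to $-\infty$ at
$-\infty$. So $z$ is a multiple root of $\Pi$ if $r$ is even, and of $\Pi-9$
if $r$ is odd.

Let $r$ be even. There are $2q$ points $\theta\in\RR/\ZZ$ with
$b(\theta)=1$. By \eqref{eq:dispersion}, at each of them $z$ is a multiple
eigenvalue of $K_{\theta,\kappa}$, where $\e^{\im\kappa}=-\epsilon$. By
interlacing, $z$ remains an eigenvalue when the last row and column are
deleted. That is, $d_{q-1}(\theta)=0$. But $d_{q-1}$ is a non-zero
trigonometric polynomial of degree $q-1$, and has at most $2q-2$ zeros.

Let $r$ and $q$ be odd. Then $b(0)=2$, and $z$ is a multiple eigenvalue of
$K_{0,0}$. Let $\widetilde J$ be $J_0$ with its entries replaced by their
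moduli, and let $E=\sqrt z$. No off-diagonal entry of $\widetilde J$
vanishes, and we conclude that all solutions of $\widetilde J\psi=E\psi$ are
$2q$-periodic. Let $\psi_\pm$ be the solutions with $\psi_\pm(0)=1$ and
$\psi_\pm(-1)=\pm1$. They are even and odd under $\ell\mapsto-1-\ell$. With
$X_\pm=\psi_\pm(q-1)$, periodicity gives
$\psi_\pm(q)=\psi_\pm(-q)=\pm X_\pm$. We have $\widetilde J(-1,0)=2$ and
$\widetilde J(q-1,q)=1$. Constancy of the Wronskian therefore gives
\begin{equation}\label{eq:wronskian}
 X_+X_-=-2 .
\end{equation}

We now work in the ring $\mathcal O$ of all algebraic integers. The entries
of $K_{0,0}$ lie in $\mathcal O$, and hence so does $E$. The off-diagonal
entries of $\widetilde J$ between the sites $0$ and $q$ are $1$ and
$|2\cos(\pi kp/q)|$ with $1\le k\le(q-1)/2$. They are units of $\mathcal O$,
because the square of their product is $b(0)/2=1$. Since
$\psi_\pm(1)=E\mp2$, the recurrence shows that $\psi_+(\ell)$ and
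$\psi_-(\ell)$ lie in $\mathcal O$ and are congruent modulo $4\mathcal O$
for $0\le\ell\le q$. Taking $\ell=q-1$ and $\ell=q$, we get
$X_+\equiv X_-$ and $X_+\equiv-X_-$ modulo $4\mathcal O$. So both $X_+$ and
$X_-$ lie in $2\mathcal O$. Then \eqref{eq:wronskian} implies
$\frac12\in\mathcal O$, which is false.
\end{proof}

We can now state the main result. By an \emph{inner gap} of the Hill band
$B_k$ we mean a gap of $\sigma(H_\alpha)$ whose closure lies in the interior
of $B_k$. The \emph{label} of a point $\lambda\in B_k$ is the number
$\cN_\alpha\bigl(\frac32D(\lambda)\bigr)$. It is constant on each inner gap.

\begin{theorem}\label{thm:graphene}
Let $q_0\in L_2(0,1)$ be real and even, and let $B_k$ be any band of the
Hill operator.
\begin{enumerate}
\item[(i)] If $\alpha$ is irrational, the labels give a bijection of the set
 of inner gaps of $B_k$ onto
 \[
  \bigl\{m+n\alpha : m,n\in\ZZ\text{ not both even}\bigr\}\cap(-1,1).
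 \]
\item[(ii)] If $\alpha$ is irrational, each label $m+n\alpha\in(-1,1)$ with
 $m$ and $n$ even is taken at exactly one point of $B_k$. These closed gaps
 form a dense subset of $(\sigma(H_\alpha)\cap B_k)\setminus\Sigma^\Dir$.
 The one with $m=n=0$ is the Dirac point $D(\lambda)=0$.
\item[(iii)] If $\alpha=p/q$ in lowest terms and $q$ is odd, then $B_k$ has
 exactly $2q-2$ inner gaps. Their labels are $r/q$ with $0<|r|<q$. If $q$ is
 even, then $B_k$ has an inner gap labelled $r/q$ for every even $r$ with
 $0<|r|<q$.
\item[(iv)] For any $\alpha$, every point of an inner gap stays outside
 $\sigma(H_\beta)$ for $\beta$ near $\alpha$. Its label is $m+n\beta$, with
 fixed integers $m$ and $n$ that are not both even.
\end{enumerate}
\end{theorem}

\begin{proof}
By Proposition~\ref{prp:reduction}, the map $\frac32D$ is a homeomorphism of
the interior of $B_k$ onto $(-3,3)$, under which $\sigma(H_\alpha)$
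corresponds to $\sigma(h_\alpha)$. If $\alpha\in\ZZ$, then
$\sigma(h_\alpha)=[-3,3]$. Otherwise $\|h_\alpha\|<3$, as is shown in
\cite{BHJ}. Indeed, $\|U+W+1\|=3$ would give unit vectors $\psi_j$ with
$U\psi_j-\psi_j\to0$ and $W\psi_j-\psi_j\to0$, contrary to the commutation
relation. So in all cases the inner gaps of $B_k$ correspond exactly to the
bounded gaps of $\sigma(h_\alpha)$.

Statement (i) is now Theorem~\ref{thm:discrete} with equal weights.

For (ii), note that $\cN_\alpha$ is continuous by Lemma~\ref{lem:floor}. A
level set of $\cN_\alpha$ with more than one point contains a gap. So
Theorem~\ref{thm:discrete} shows that each even label is taken exactly once,
at a point of the spectrum. The even labels are dense in $(-1,1)$, and
$\cN_\alpha$ is not constant near any point of $\sigma(h_\alpha)$. This
proves the density.

Statement (iii) follows from Lemma~\ref{lem:rational} and the discussion
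before it. Statement (iv) follows from Lemmas~\ref{lem:streda}
and~\ref{lem:parity}.
\end{proof}

The remaining gaps of $\sigma(H_\alpha)$ are known from \cite{BHJ,KP}. For
$\alpha\in\ZZ$ they are the gaps of the Hill operator. For $\alpha\notin\ZZ$
each Hill gap, open or closed, widens to a component of
$\{|D|>\frac23\|h_\alpha\|\}$, and one point of $\Sigma^\Dir$ cuts this
component in two.

For a weak field, the labels $n\alpha$ belong to the Landau levels near the
Dirac point. Odd $n$ correspond to the spaces between consecutive levels.
Even $n$ would separate the two copies of one level that come from the two
Dirac cones. Taking $m=0$ in the theorem shows that no such splitting
occurs, not even an exponentially small one.

\begin{corollary}
Let $\alpha$ be irrational and $|n\alpha|<1$. In every Hill band, the gap of
$H_\alpha$ labelled $n\alpha$ is open if and only if $n$ is odd.
\end{corollary}

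\section{Spectra of magnetic nano-tube operators}
\label{sec:tubes}

Without a field, the gaps of a nano-tube depend on $\bp$ through a
congruence modulo $3$ \cite[Theorem 4.3]{KP}. An irrational flux through the
hexagons removes this dependence.

\begin{theorem}\label{thm:tubes}
Let $\bp\in V_0\setminus\{o\}$, and let the flux around the tube be
arbitrary.
\begin{enumerate}
\item[(i)] If $\alpha$ is irrational, then
 $\sigma(H_{\alpha,\bp})=\sigma(H_\alpha)$. Hence the open and closed gaps
 of the nano-tube are those of Theorem~\ref{thm:graphene}(i) and (ii). In
 particular, no gap opens at $D(\lambda)=0$.
\item[(ii)] If $\alpha$ is rational, then
 $\sigma(H_{\alpha,\bp})\subset\sigma(H_\alpha)$. Hence the gaps of
 Theorem~\ref{thm:graphene}(iii) contain no spectrum of the nano-tube.
\end{enumerate}
\end{theorem}

\begin{proof}
Define $h_1,h_2,h_3$, $U$, $W$ and $Z$ on the tube as in
Section~\ref{sec:discrete}. The commutator
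$UWU^{-1}W^{-1}=h_3(h_1h_3h_2)^2h_3$ is the phase around one hexagon. So $U$
and $W$ define a representation of $\cA_\alpha$. The spectrum of
$h_{\alpha,\bp}$ is symmetric, and $h_{\alpha,\bp}^2$ is unitarily
equivalent to $Z^*Z\oplus ZZ^*$ in this representation. The same holds for
$h_\alpha$ in the faithful regular representation. Therefore
$\sigma(h_{\alpha,\bp})\subset\sigma(h_\alpha)$. For irrational $\alpha$ the
algebra $\cA_\alpha$ is simple (see \cite{Rieffel}), so both representations
are faithful and the spectra are equal. It remains to apply
Proposition~\ref{prp:reduction}.
\end{proof}

\section{Final remarks}
\label{sec:remarks}

\begin{itemize}
\item We have not decided the gaps labelled $r/q$ with $q$ even and $r$ odd.
 They can close: for $\alpha=1/2$, the bands of $h_\alpha$ touch at
 $\pm\sqrt3$ \cite{HKR}. We do not know whether this happens for any even
 $q>2$. Our proof also gives no explicit lower bounds for the lengths of the
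 open gaps.

\item For $\alpha=p/q$, the equation $mq+np=r$ determines the Hall
 conductance $n$ of the gap labelled $r/q$ only modulo $q$. If $r$ is even,
 every second solution of this equation is an even pair. So
 Lemma~\ref{lem:parity} determines $n$ modulo $2q$. Agazzi, Eckmann and Graf
 \cite[Table 1]{AEG} found numerically that the square lattice rule
 $|n|<q/2$ fails on the honeycomb lattice. The values $n=\pm2$ that they
 reject at the fluxes $1/5$, $1/6$, $1/7$ and $2/5$ all have $m=0$, and are
 thus excluded by the lemma. Their remaining exception, $n=\pm3$ at the flux
 $1/7$, is not explained by parity.

\item The sums $\varphi_j$ in the proof of Lemma~\ref{lem:parity} are
 versions of the unbounded traces on the crossed product of $\cA_\beta$ by
 the flip \cite{Walters}. Restricting Chern numbers by symmetry eigenvalues
 is a familiar idea in physics; see \cite{FGB}, and \cite{GC} for the
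 honeycomb lattice with rational flux. The additional input in our proof is
 the oscillation theorem, which allows each reflection index only the values
 $0$ and $1$.

\item By Theorem~\ref{thm:discrete}, the labels of open gaps are dense in
 $(-1,1)$, and by Lemma~\ref{lem:floor}, $\mu$ has no atoms. So for
 irrational $\alpha$, the spectrum of $h$ is a Cantor set for all positive
 weights. For equal weights this was proved in \cite{BHJ}.

\item The evenness of $q_0$ can be dropped, with the edges directed from
 $V_0$ to $V_1$. Let $c_\lambda$ and $s_\lambda$ be the cosine-like and
 sine-like solutions on an edge. By the resolvent formula of \cite{BGP}, a
 point $\lambda\notin\Sigma^\Dir$ is in $\sigma(H_\alpha)$ if and only if
 $h_\alpha-3\operatorname{diag}(c_\lambda(1),s_\lambda'(1))$ is not
 invertible on $\ell_2(V_0)\oplus\ell_2(V_1)$. This means that
 $9c_\lambda(1)s_\lambda'(1)\in\sigma(h_\alpha^2)$. The function
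 $4c_\lambda(1)s_\lambda'(1)-2$ is the discriminant for the even
 $2$-periodic extension of $q_0$. So each band of that Hill operator
 contains a homeomorphic copy of $\sigma(h_\alpha)\cap[0,3]$. For irrational
 $\alpha$, the gaps with non-zero even labels therefore stay closed, even
 when the asymmetry of $q_0$ opens a gap at the Dirac point.
\end{itemize}

\begin{thebibliography}{99}

\bibitem{AEG} A.~Agazzi, J.-P.~Eckmann and G.~M.~Graf, \emph{The colored
Hofstadter butterfly for the honeycomb lattice}, J. Stat. Phys. \textbf{156}
(2014), 417--426.

\bibitem{AJS} A.~Avila, S.~Jitomirskaya and C.~Sadel, \emph{Complex
one-frequency cocycles}, J. Eur. Math. Soc. \textbf{16} (2014), 1915--1935.

\bibitem{AYZ} A.~Avila, J.~You and Q.~Zhou, \emph{Dry Ten Martini Problem in
the non-critical case}, arXiv:2306.16254.

\bibitem{BHJ} S.~Becker, R.~Han and S.~Jitomirskaya, \emph{Cantor spectrum
of graphene in magnetic fields}, Invent. Math. \textbf{218} (2019),
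979--1041.

\bibitem{BZ} S.~Becker and M.~Zworski, \emph{Magnetic oscillations in a
model of graphene}, Comm. Math. Phys. \textbf{367} (2019), 941--989.

\bibitem{BF} D.~S.~Borgnia and M.~Faust, \emph{The Dry Ten Martini Problem
at criticality}, arXiv:2112.06869v3 (2026).

\bibitem{BFL} D.~S.~Borgnia, M.~Faust and L.~Li, \emph{Persistence of
unitary almost Mathieu operator gaps: ten dry martinis, five on the rim},
arXiv:2610.42120.

\bibitem{BJ} J.~Bourgain and S.~Jitomirskaya, \emph{Continuity of the
Lyapunov exponent for quasiperiodic operators with analytic potential},
J. Stat. Phys. \textbf{108} (2002), 1203--1218.

\bibitem{BGP} J.~Br\"uning, V.~Geyler and K.~Pankrashkin, \emph{Spectra of
self-adjoint extensions and applications to solvable Schr\"odinger
operators}, Rev. Math. Phys. \textbf{20} (2008), 1--70.

\bibitem{CEY} M.-D.~Choi, G.~A.~Elliott and N.~Yui, \emph{Gauss polynomials
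and the rotation algebra}, Invent. Math. \textbf{99} (1990), 225--246.

\bibitem{CS} W.~Craig and B.~Simon, \emph{Subharmonicity of the Lyaponov
index}, Duke Math. J. \textbf{50} (1983), 551--560.

\bibitem{Eastham} M.~S.~P.~Eastham, \emph{The Spectral Theory of Periodic
Differential Equations}, Scottish Academic Press, Edinburgh, 1973.

\bibitem{Elliott} G.~A.~Elliott, \emph{Gaps in the spectrum of an almost
periodic Schr\"odinger operator}, C. R. Math. Rep. Acad. Sci. Canada
\textbf{4} (1982), 255--259.

\bibitem{FGB} C.~Fang, M.~J.~Gilbert and B.~A.~Bernevig, \emph{Bulk
topological invariants in noninteracting point group symmetric insulators},
Phys. Rev. B \textbf{86} (2012), 115112.

\bibitem{GC} Q.~Gao and W.~Chen, \emph{Topological constraints on the
electronic band structure of hexagonal lattice in a magnetic field},
arXiv:2512.21966.

\bibitem{GJY} L.~Ge, S.~Jitomirskaya and J.~You, \emph{The supercritical Ten
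Martini Problem}, arXiv:2611.13068.

\bibitem{Han} R.~Han, \emph{Dry Ten Martini problem for the non-self-dual
extended Harper's model}, Trans. Amer. Math. Soc. \textbf{370} (2018),
197--217.

\bibitem{HKR} B.~Helffer, P.~Kerdelhu\'e and J.~Royo-Letelier,
\emph{Chambers's formula for the graphene and the Hou model with kagome
periodicity and applications}, Ann. Henri Poincar\'e \textbf{17} (2016),
795--818.

\bibitem{JM} S.~Jitomirskaya and C.~A.~Marx, \emph{Analytic quasi-periodic
cocycles with singularities and the Lyapunov exponent of extended Harper's
model}, Comm. Math. Phys. \textbf{316} (2012), 237--267.

\bibitem{KP} P.~Kuchment and O.~Post, \emph{On the spectra of carbon
nano-structures}, Comm. Math. Phys. \textbf{275} (2007), 805--826.

\bibitem{vM} P.~van Mouche, \emph{The coexistence problem for the discrete
Mathieu operator}, Comm. Math. Phys. \textbf{122} (1989), 23--33.

\bibitem{Pan} K.~Pankrashkin, \emph{Spectra of Schr\"odinger operators on
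equilateral quantum graphs}, Lett. Math. Phys. \textbf{77} (2006), 139--154.

\bibitem{PV} M.~Pimsner and D.~Voiculescu, \emph{Imbedding the irrational
rotation $C^*$-algebra into an AF-algebra}, J. Operator Theory \textbf{4}
(1980), 201--210.

\bibitem{Riedel} N.~Riedel, \emph{Persistence of gaps in the spectrum of
certain almost periodic operators}, arXiv:math/0504088.

\bibitem{Rieffel} M.~A.~Rieffel, \emph{$C^*$-algebras associated with
irrational rotations}, Pacific J. Math. \textbf{93} (1981), 415--429.

\bibitem{STK} M.~Sato, D.~Tobe and M.~Kohmoto, \emph{Hall conductance,
topological quantum phase transition, and the Diophantine equation on the
honeycomb lattice}, Phys. Rev. B \textbf{78} (2008), 235322.

\bibitem{Streda} P.~St\v reda, \emph{Theory of quantised Hall conductivity
in two dimensions}, J. Phys. C \textbf{15} (1982), L717--L721.

\bibitem{Walters} S.~G.~Walters, \emph{Projective modules over the
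non-commutative sphere}, J. London Math. Soc. \textbf{51} (1995), 589--602.

\end{thebibliography}
\end{document}
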